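\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\newtheoremstyle{stat}{10pt}{10pt}{\itshape}{}{}{:}{ }{\textbf{(\thmnumber{#2})} \textsc{\thmname{#1}}}
\theoremstyle{stat}
\numberwithin{equation}{section}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Defn}[equation]{Definition}

\title{Nonabelian pairs and the topology of symplectic Calabi--Yau $4$-manifolds}
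\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We show that a closed symplectic four-manifold with torsion canonical class and $b_1>0$ maps to a torus bundle over the torus, inducing isomorphisms on homology and on profinite completions of fundamental groups. It follows that a symplectic Calabi--Yau four-manifold with residually finite fundamental group is homeomorphic to the K3 surface, the Enriques surface or a torus bundle over the torus. The proof uses the determinant of bundles of higher rank, in a way that resembles Donaldson and Smith's use of the Abel--Jacobi map. Its main step is a recursion, in the rank, for a count of projectively flat connections.
\end{abstract}

\section{Introduction}

A closed connected symplectic four-manifold is called \emph{symplectic Calabi--Yau} if its canonical class is torsion. The known examples are the K3 surface, the Enriques surface and the orientable $T^2$-bundles over $T^2$. Li \cite{Li1} and Donaldson \cite{Do} asked whether there are others. The question has a smooth part and a topological part, and the difficulty in the topological part is the fundamental group. We prove the

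\begin{Thm}\label{main}
Let $X$ be a symplectic Calabi--Yau four-manifold with $b_1(X)>0$. There are an orientable $T^2$-bundle $Z$ over $T^2$ and a map $X\to Z$ such that
\begin{enumerate}
\item $\pi_1X\to\pi_1Z$ is onto, and its kernel is the intersection of the subgroups of finite index in $\pi_1X$;
\item the covering space of $X$ defined by this kernel is acyclic.
\end{enumerate}
\end{Thm}

\noindent Thus $X$ and $Z$ have the same integral cohomology ring, and their fundamental groups have the same profinite completion.

\begin{Cor}\label{homeo}
A symplectic Calabi--Yau four-manifold with residually finite fundamental group is homeomorphic to the K3 surface, the Enriques surface or a $T^2$-bundle over $T^2$.
\end{Cor}

\noindent This falls short of a full answer to the question in two ways. We do not prove that the fundamental group is always residually finite, and we say nothing about the smooth structure.

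Earlier work controls the rational homology. Morgan and Szab\'o \cite{MS} treated the simply connected case. Bauer \cite{Ba} and Li \cite{Li2} showed that in general
\begin{equation}\label{BL}
\begin{array}{ll}
\text{either} & b_1=0\ \text{ and }\ (\chi,\sigma)=(24,-16)\text{ or }(12,-8),\\
\text{or} & 2\le b_1\le4\ \text{ and }\ \chi=\sigma=0.
\end{array}
\end{equation}
The case $b_1=0$ of (\ref{homeo}) is a known consequence. For $b_1>0$, Friedl and Vidussi \cite{FV} determined the homeomorphism type when $\pi_1X$ is assumed to be the group of a known example, and there are classification results when $X$ is assumed to fibre \cite{BF,LN}. Applying (\ref{BL}) to finite covers bounds their rational Betti numbers, but gives no bound on the torsion in their homology. We shall bound the Betti numbers modulo every prime, and also produce enough finite quotients to recover a torus fibre.

One step of the method resembles Donaldson and Smith's proof of Taubes' theorem on the canonical class \cite[Section 5]{DS}. They count families of divisors on curves, that is, of line bundles with a section. The Abel--Jacobi map forgets the section. They choose their equations so that this map takes solutions to solutions of an abelian problem, which for $b_+$ large enough has almost none. All solutions are then confined to the locus where the Abel--Jacobi map fails to be a submersion, and the count becomes an Euler class on a projective space.

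We use a similar mechanism for pairs consisting of a bundle of rank $r$ and a spinor, working on $X$ itself rather than on the fibres of a pencil. Reducible pairs have an Abel--Jacobi map, given by the determinant of the summand containing the spinor. When that summand has rank at least two, the equations can be chosen so that this map takes solutions to abelian instantons, and there are none. For a summand of rank one this is impossible, and Taubes' solution survives. The resulting identity, between Euler classes on two projective bundles, relates rank $r$ to rank $r-1$.

The argument can also be read as a case of the monopole cobordism of Pidstrigach--Tyurin \cite{PT}, Okonek--Teleman \cite{OT} and Feehan--Leness \cite{FL}. Zentner \cite{Ze} set this up in higher rank, and proposed deforming the trace of the equations to remove the summands of rank at least two. Mochizuki \cite{Mo} obtained rank-lowering formulae for algebraic surfaces. The numbers we study are instances of the invariants of Mari\~no--Moore \cite{MM} and Kronheimer \cite{Kr}, and our perturbations are modelled on the holonomy perturbations of \cite{Kr}. All our instanton numbers are less than one, so no gluing theory is needed.

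\medskip
\noindent\textbf{Outline of the paper:}
\begin{enumerate}
\item After passing to a cover, Taubes' results describe all the abelian solutions that we meet (section 2).
\item We define a count $D_r$ of projectively flat connections of rank $r$, and state a recursion for it (section 3).
\item We write down equations for pairs which are compatible with the determinant map (section 4). Their solution space is compact, and only summands of rank one occur (section 5 and the Appendix).
\item Localisation proves the recursion (section 6).
\item The group $H^1(X;\F_p)$ acts on the moduli spaces of rank $p$. If it were large, their invariants would be too divisible to satisfy the recursion (section 7).
\item The bound on $H^1(\,\cdot\,;\F_p)$ for all finite covers, together with the existence of projectively flat connections, gives (\ref{main}) (section 8).
\end{enumerate}

\section{The abelian equations}

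Until the end of section 8, $(X,\omega)$ is symplectic Calabi--Yau with $b_1>0$. The same is true of its finite covers, which we always take to be connected. By (\ref{BL}), $b_+=b_1-1$, and $H=H^2(X;\Z)/\mathrm{torsion}$ is a non-zero even unimodular lattice of signature zero.

Fix a map $X\to T^2$ which is onto on $\pi_1$, and let $\Phi\in H^2(X;\Z)$ be the pull-back of the orientation class, so $\Phi^2=0$. A finite cover inherits such a map, to a finite cover of $T^2$.

\begin{Defn}
$X$ is \emph{$N$-prepared} if we are given $e,f\in H^2(X;\Z)$ with
$$e^2=f^2=0,\qquad e\cdot f=1,\qquad f\cdot\Phi=0,$$
which in the case $b_+=1$ also satisfy $0<f\cdot\omega<(e\cdot\omega)/4N^3$.
\end{Defn}

\begin{Lem}\label{prepare}
Given $N$, for every large prime $q$ there is a cover of $X$, of degree $1$ or $q$, which can be $N$-prepared.
\end{Lem}

\begin{proof}
If $b_+\ge2$, take $f$ primitive and isotropic with $\Phi\in\Z f$ in $H$, and complete it to a hyperbolic pair.

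If $b_+=1$, then $H$ has a hyperbolic basis $e,f$ on which $\omega$ is positive. Let $X'$ be the $q$-fold cover induced from the first factor of $T^2$. We may assume $b_+(X')=1$, so that $X'$ has a similar basis. Pull-back multiplies the form by $q$. After naming the bases suitably, it therefore takes $e$ to $e'$ and $f$ to $qf'$. Then $f'\cdot\omega=f\cdot\omega$ and $e'\cdot\omega=q\,e\cdot\omega$, which gives the inequality. The isotropic class $\Phi$ pulls back to $q\Phi'$, so for large $q$ it is not a non-zero multiple of $e$. Hence $\Phi\in\Z f$ in $H$, and $f'\cdot\Phi'=0$.
\end{proof}

From now until the end of section 6, $X$ is $N$-prepared. Write $x^+\in H^+$ for the self-dual part of a real class $x$. After a small change in $\omega$, we can choose a compatible $J$ such that, for the associated metric:
\begin{itemize}
\item[(G1)] $x^+\neq0$ for every non-zero rational class $x$;
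\item[(G2)] if $b_+\ge2$, two independent rational classes have independent self-dual parts;
\item[(G3)] if $b_+=1$, every irreducible $J$-holomorphic curve has non-negative square.
\end{itemize}
Indeed, the metrics for which a given non-zero real class is anti-self-dual are cut out transversally, in codimension $b_+$ \cite[\S4.3]{DK}. So if $b_+\ge2$, a generic metric satisfies (G1) and (G2). Take one close to an almost-K\"ahler metric, replace $\omega$ by its self-dual harmonic projection, and rescale conformally. If $b_+=1$, make the ray of $[\omega]$ irrational and take $J$ generic. Then simple curves have non-negative index, hence positive genus, and (G3) follows from adjunction. When $b_+=1$ we normalise $e\cdot\omega=1$.

Let $S^\pm$ be the canonical spinor bundles, with their canonical connection. The Todd class is rationally trivial, so the Dirac operator coupled to a bundle $E$ has index $\ch_2(E)$. We identify imaginary self-dual forms $\nu$ with trace-free Hermitian endomorphisms of $S^+$, so that $F_A^+$ has coefficient one in the Weitzenb\"ock formula. Write $[\nu]\in H^+$ for the harmonic part of $i\nu/2\pi$. The Seiberg--Witten equations, for a connection $B$ on a line bundle $L$ and a section $\psi$ of $S^+\otimes L$, are
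\begin{equation}\label{SW}
D_B\psi=0,\qquad F_B^+=(\psi\psi^*)_0+\nu .
\end{equation}
The \emph{wall} for $c=c_1(L)$ is the set where $[\nu]=c^+$. We use three known facts.
\begin{itemize}
\item For Taubes' large perturbations, which have $[\nu]\cdot\omega\gg0$, the trivial bundle carries exactly one solution up to gauge, and it is non-degenerate \cite{T1}. Any other given $L$ carries none, unless $c$ is dual to a non-empty $J$-holomorphic curve \cite{T2}.
\item By charge conjugation there are perturbations with $[\nu]\cdot\omega\ll0$ for which $L$ carries no solution if $c\cdot\omega>0$.
\item If $b_+=1$ and $c^2=0$, the signed counts on the two sides of the wall differ by $\pm\,c\cdot\Phi$ \cite{LL}.
\end{itemize}

\begin{Lem}\label{abelian}
Let $\mu\in(H\otimes\Q)\setminus H$, with $0<\mu\cdot\omega<1$ if $b_+=1$, and let $[\nu_*]=\mu^+$. For each $c\in H$ there is a path from $\nu_*$ to a perturbation $\nu_c$, missing the wall for $c$, such that the solutions of (\ref{SW}) for $\nu_c$, on all line bundles of class $c$, are as follows.
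\begin{enumerate}
\item[(a)] If $c=0$ there is only Taubes' solution.
\item[(b)] If $b_+=1$ and $c=bf$, with $b>0$ and $c\cdot\omega<\mu\cdot\omega$, there are finitely many. They are non-degenerate, with signed count zero on each line bundle.
\item[(c)] Otherwise there are none.
\end{enumerate}
\end{Lem}

\begin{proof}
If $b_+\ge2$ the wall does not separate. Use the first fact when $c\cdot\omega\le0$ and the second when $c\cdot\omega>0$.

Let $b_+=1$. If $c\cdot\omega>\mu\cdot\omega$, use the second fact. If $c\cdot\omega<\mu\cdot\omega$, then $\nu_*$ is on Taubes' side of the wall. By (G3) the class of a curve is a non-negative combination of $e$ and $f$, and it is a multiple of $f$ if its area is less than $1$. This gives (a) and (c). In case (b) take $\nu_c$ generic. The count vanishes by the second and third facts, since $f\cdot\Phi=0$.
\end{proof}

\section{Moduli of bundles and the recursion}

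For a Hermitian bundle $E$ of rank $r$ put
$$\mu(E)=c_1(E)/r,\qquad k(E)=\tfrac12c_1(E)^2-r\ch_2(E).$$
Lowering $c_2$ by $\ell$ lowers $k$ by $r\ell$. We use unitary connections of class $L^6_1$ inducing a fixed smooth connection $\theta$ on $\det E$, and the group $\cG$ of $L^6_2$ unitary gauge transformations with constant determinant. An \emph{instanton} is a connection for which the trace-free part of $F_A^+$ vanishes. This equation has index $4k(E)$. By Chern--Weil theory it has no solutions if $k(E)<0$, and its solutions are projectively flat if $k(E)=0$.

If $c_1(E)\cdot f=1$, every instanton is irreducible. For a proper parallel subbundle would have slope $\mu(E)$, by (G1), whereas $\mu(E)\cdot f=1/r$.

For $0\le k<r$ let $E_{r,k}$ be the bundle of rank $r$ with $c_1=e+kf$ and $\ch_2=0$, so $k(E_{r,k})=k$. Let $M(r,k)$ be its space of instantons. By Uhlenbeck's theorem this is a compact subset of the Banach manifold $\cB^*$ of irreducible connections modulo $\cG$. It is unchanged by tensoring with a line bundle.

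Using $J$, the operator $d_A^*+d_A^+$ has the symbol of the adjoint Dirac operator coupled to the trace-free endomorphisms of $E$. So it is canonically homotopic to a complex linear operator. We use the resulting \emph{complex orientation} for all our moduli problems.

We do not perturb the instanton equation. The compact zero set of an oriented Fredholm section has a virtual class, constructed as follows. Map a finite-dimensional complex vector space $W$ to the sections of the target bundle, so as to span the cokernels along the zero set. Nearby, the solutions modulo $W$ form an oriented manifold with a map to $W$, which we call a \emph{thickening}. One integrates over it against the pulled-back Thom class. This can be done equivariantly for a compact group of symmetries. All integrals below are virtual.

Let $\lambda$ be the determinant line of the Dirac operator, coupled to $E$, on a spin surface dual to $f$. Scalars act on it with weight $c_1(E)\cdot f=1$. So $E\otimes\lambda^{-1}$ descends to a universal bundle $\EE$ on $\cB^*\times X$. For $x\in\{1,f\}$ let $I_j(x)$ be the part of degree $2j$ of $(\ch(\EE)\,x)/[X]$, where $E=E_{r,k}$. Then
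$$I_0(1)=0,\qquad I_0(f)=1,\qquad I_1(f)=0 .$$
Let $L_f$ be the line bundle of class $f$. The index of the Dirac family coupled to $\EE\otimes L_f^{m}$ has rank $m$, with
\begin{equation}\label{chind}
\ch_1=I_1(1),\qquad \ch_2=I_2(1)+mI_2(f).
\end{equation}
Define
$$D_r=\int_{M(r,0)}\!1,\quad \alpha_r=\tfrac12\int_{M(r,1)}\!I_1(1)^2,\quad \beta_r=\int_{M(r,1)}\!I_2(1),\quad \gamma_r=\int_{M(r,1)}\!I_2(f).$$
Thus $D_r$ is an integer counting projectively flat connections, and $D_1=1$.

\begin{Prop}\label{recursion}
There is a sign $\epsilon$ such that, after multiplying the orientations in rank $r$ by $\epsilon^{r-1}$,
\begin{align*}
D_{r-1}&=\alpha_r+\beta_r-\gamma_r &&(2\le r\le N),\\
D_{r+1}&=\alpha_r-\beta_r-\gamma_r &&(2\le r<N),\\
\alpha_r&=\alpha_{r-1},\quad \beta_r=\beta_{r-1}-2\alpha_r &&(3\le r\le N).
\end{align*}
\end{Prop}

\noindent The proof occupies the next three sections. We record an immediate consequence.

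\begin{Cor}\label{poly}
In this range $D_{r+1}-D_{r-1}=-2\beta_r$ is an affine function of $r$. In particular, for odd $r\le N$, $D_r$ is a polynomial in $r$ of degree at most two.
\end{Cor}

\section{The determinant map}

Fix $(k,m)\in\{(1,-1),(1,0),(0,1)\}$ and $r\le N$ with $k+m<r-1$. Put $E=E_{r,k}\otimes L_f^m$, so that
$$c_1(E)=e+nf,\qquad n=k+rm,\qquad |n|\le r,\qquad \ch_2(E)=m .$$
For $\ell\ge0$ let $E^\ell$ be obtained from $E$ by lowering $c_2$ by $\ell$. All these bundles have the same determinant connection $\theta$, and the constructions of this section apply to each of them. Put $\mu=\mu(E)$ and $\nu_*=F_\theta^+/r$. These satisfy the hypotheses of (\ref{abelian}).

A \emph{pair} consists of a connection $A$ and an $L^6_1$ section $\varphi$ of $S^+\otimes E$ with $\|\varphi\|_{L^2}=1$. Both are continuous. Let $E_\varphi$ be the smallest parallel subbundle such that $\varphi$ lies in $S^+\otimes E_\varphi$, and call its rank $a$ the \emph{type} of the pair. Our first task is to detect $E_\varphi$ by an expression which is smooth in the pair.

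Given an isotopy $(g_t)_{0\le t\le1}$ of $X$ starting at the identity, and a section $w$ of $(S^+)^*$ with $|w|\le1$, we get a continuous section of $E$. Its value at $x$ is the parallel transport of $w(\varphi)$ from $g_1(x)$ back along the track of $x$. Choose a $C^1$-dense sequence of such data. Multiply the $j$-th section by $2^{-j}\exp(-l_j)$, where $l_j$ bounds the lengths of the tracks, and call the result $s_j'$. Every smooth path is a track of an isotopy, so the $s_j'(x)$ span $(E_\varphi)_x$ for every $x$. Put
$$s_j=s_j'\Big/\Big(\sum_i|s_i'|^2\Big)^{1/2},\qquad P=\sum_js_js_j^*,\qquad h=\tr(P-P^2).$$
Then $P\ge0$ has trace one and image $E_\varphi$. The function $h$ vanishes identically if $a=1$, and is everywhere positive otherwise.

The $i$-th derivative of parallel transport with respect to $A\in C^0$ is bounded by the $i$-th power of the length. Hence the $s_j$ and $P$ are smooth maps from $C^0$ pairs to $C^0$ sections, and each derivative of $s_j$ is locally bounded uniformly in $j$.

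Let $\delta>0$. Let $\rho\in[0,1]$ be a smooth function of $\int_Xh$, equal to $1$ when $\int h\le\delta/2$ and to $0$ when $\int h\ge\delta$. Define
\begin{equation}\label{Pi}
\Pi=\rho\Big(\frac P2+\frac{1-P}{2r-2}\Big)+(1-\rho)\,\frac{P-P^2}{h}.
\end{equation}
This too is smooth in the pair. Inspecting eigenvalues gives
\begin{equation}\label{Piprops}
\tr\Pi=1,\qquad 0\le\Pi\le\tfrac12,\qquad \tr(P\Pi)\to\tfrac12\ \text{ as }h\to0,
\end{equation}
the last uniformly in $\rho$.

Let $\xi\in H^2(X;\R)$ be the harmonic part of $\frac i{2\pi}\tr(PF_A)$. For a pair of type one, $\xi=c_1(E_\varphi)$. Let $q(\varphi)$ be the part of $\varphi\varphi^*$ which is trace-free on $S^+$. For $t\ge0$ put
$$\Xi=t\,q(\varphi)+\eta(t,\xi)\otimes P,\qquad \tau=\tr_E\Xi,$$
where $\eta$ is a bounded smooth family of imaginary self-dual forms with $\eta(0,\cdot)=0$, to be chosen below. Our equations, for a triple $(A,\varphi,t)$, are
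\begin{equation}\label{eqs}
F_A^+-\nu_*\otimes1=\Xi-\tau\otimes\Pi+V_0,\qquad D_A\varphi=V_1 .
\end{equation}
Both sides of the first equation are trace-free on $E$.

The usual monopole equations have $1/r$ in place of $\Pi$. Our $\Pi$ is supported on $E_\varphi$ when $\rho=0$. The determinant connection of $E_\varphi$ then satisfies $F^+=a\nu_*$, which has no solution for $a<r$. This is the counterpart of making the Abel--Jacobi map holomorphic in \cite{DS}.

The terms $V_0,V_1$ provide transversality. Let $C$ run over the commutators $[s_is_j^*,s_{i'}s_{j'}^*]$. Let $w_0$ and $w_1$ run over countable dense sets of sections of $\mathfrak{sl}(S^+)$ and $S^-$ of norm at most one. Then $V_0$ is $t/(1+t)$ times a real linear combination of the Hermitian parts of the $w_0\otimes C$, and $V_1$ is $t/(1+t)$ times a combination of the $w_1\otimes Cs_j$. The coefficients form a vector $v$ in the open unit ball of $\ell^1$. These terms are smooth, equivariant and uniformly bounded. They are supported on $E_\varphi$, and depend only on the restriction of the triple to it.

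At a point where $h\to0$, all the $s_j$ approach a common line, uniformly in $j$. So $V_0,V_1\to0$ there, uniformly in $v$. In particular they vanish in type one.

The non-local terms in (\ref{eqs}) factor through $C^0$ or through a finite-dimensional space. They therefore change the linearisation by a compact operator. The following is proved in the Appendix.

\begin{Prop}\label{limits}
For solutions of (\ref{eqs}) on the bundles $E^\ell$, the quantities $t$, $\ell$, $\|\varphi\|_{L^\infty}$, $\|F_A^+\|_{L^\infty}$ and $\|F_A\|_{L^2}$ are bounded in terms of $\|\eta(t,\xi)\|_{L^\infty}$, independently of $\delta$ and $v$.

A sequence of solutions on $E^\ell$, in which $\delta$ and $v$ may vary, has a subsequence which converges up to gauge, locally weakly in $L^6_1$ off a finite set, to a triple on some $E^{\ell'}$ with $\ell'\ge\ell$. Along it $\varphi$, $s_j$ and $P$ converge boundedly almost everywhere, $F_A$ converges weakly in $L^2$, and $\xi$ converges. If $\delta$ and $v$ are fixed the limit is a solution, and if also $\ell'=\ell$ the convergence is strong on $X$.
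\end{Prop}

We can now choose $\eta$. By (\ref{limits}), there is a closed ball in $H^2(X;\R)$ containing $\xi$ for every solution at which $\eta$ vanishes. Enlarge it to contain the finitely many classes in (\ref{abelian})(a) and (b), and let $\cS$ be its intersection with $H$.

For $c\in\cS$ let $\nu_c(s)$ be a smooth path as in (\ref{abelian}), equal to $\nu_c$ for $s\ge1$. These paths miss the walls. So there is $t_0>0$ such that all solutions of (\ref{SW}) along them have $2\|\psi\|^2_{L^2}>t_0$. Let $\zeta_c$ be a bump function with $\zeta_c(c)=1$, whose support contains no other point of $H$. Put
$$\eta(t,\xi)=2\sum_{c\in\cS}\zeta_c(\xi)\big(\nu_c(t/t_0)-\nu_*\big).$$
Then for every solution, $\xi$ lies in a fixed closed set which meets $H$ only in $\cS$.

\section{Strata in the space of pairs}

At $t=0$ a solution is an instanton with a harmonic spinor. Then $\ell=0$ and the type is $r$. We examine the other solutions one type at a time.

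Suppose the type is one. Let $B$ be the connection on $E_\varphi$, and let $c=\xi\in\cS$ be its class. Then (\ref{eqs}) says that $E_\varphi^\perp$ is an instanton and that
\begin{equation}\label{line}
D_B\varphi=0,\qquad F_B^+=\nu_*+\tau/2 .
\end{equation}
This is (\ref{SW}) for $\psi=(t/2)^{1/2}\varphi$ and $\nu=\nu_c(t/t_0)$. By the choice of $t_0$, the solutions of (\ref{line}) have $t>t_0$, and they correspond exactly to those listed in (\ref{abelian}).

\begin{Lem}\label{typeone}
Solutions of type one have $\ell=0$. They form one copy of $M(r-1,k+m)$, with $c=0$, together with copies of $M(r-1,0)$ with $c=f$. The latter occur only when $b_+=1$ and $k+m=1$, and are indexed by the solutions of class $f$ in (\ref{abelian})(b).
\end{Lem}

\begin{proof}
We have $c=bf$ with $b\ge0$, and $0\le k(E_\varphi^\perp)=k+m-b-(r-1)\ell$. Now use $k+m\le1$ and $k+m<r-1$.
\end{proof}

For a bundle $E_1$ of rank $a$ put $d(E_1)=c_1(E_1)^2-(2a-1)\ch_2(E_1)$. Then $2d(E_1)$ is the sum of the real indices of the instanton and Dirac operators on $E_1$.

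\begin{Lem}\label{middle}
Let $\delta$ be sufficiently small, and $v$ arbitrary. If $b_+\ge2$ there are no solutions of type $1<a<r$ on any $E^\ell$. If $b_+=1$ every such solution has $d(E_\varphi)<0$.
\end{Lem}

\begin{proof}
Put $E_2=E_\varphi^\perp$, of rank $s\le r-2$ and slope $\mu_2$. On $E_2$ the equation reads
$$F^+=\Big(\nu_*-\frac{\rho\,\tau}{2r-2}\Big)\otimes1 .$$
So $E_2$ is an instanton, and $(\mu_2-\mu)^+=-\rho[\tau]/(2r-2)$. We claim that for small $\delta$
\begin{equation}\label{segment}
(\mu_2-\mu)^+=\kappa\,(\mu-c)^+,\qquad 0\le\kappa\le\frac1{r-1},
\end{equation}
for some $\kappa$ and some class $c$ from (\ref{abelian})(a) or (b).

This is clear if $\rho=0$. So if the claim fails, it fails for a sequence of solutions with $\int h\le\delta\to0$. By the curvature bound we may assume that $s$ and $\mu_2$ are constant, that $\rho$ converges, and that the sequence converges as in (\ref{limits}). The limit has $h=0$, so it has type one, with class $c\in\cS$.

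Multiply the first equation of (\ref{eqs}) by $P$ and take the trace on $E$. Almost everywhere $\tr(P\Xi)-\tau\to0$, $\tr(P\Pi)\to\frac12$ and $V_0,V_1\to0$. Hence the limit satisfies (\ref{line}). So $c$ is one of the stated classes, and $[\tau]\to2(c-\mu)^+$. This gives (\ref{segment}) with $\kappa=\lim\rho/(r-1)$, and proves the claim.

If $b_+\ge2$ then $c=0$, and (G1) and (G2) give $\mu_2=(1+\kappa)\mu$. So $\mu_2\cdot f$ lies in $[1/r,1/(r-1)]$. This is impossible for an integer multiple of $1/s$.

If $b_+=1$, write $c_1(E_2)=xe+yf$ and $\varepsilon=f\cdot\omega<1/4r^3$. Since $0\le c\cdot\omega<\mu\cdot\omega=(1+n\varepsilon)/r$, equation (\ref{segment}) gives
$$\frac1{2r}\le\frac sr(1+n\varepsilon)\le x+y\varepsilon\le\frac s{r-1}(1+n\varepsilon)\le1-\frac1{2r}.$$
So either $x\le0$ and $y>2r^2$, or $x\ge1$ and $y<-2r^2$. In both cases the numbers
$$c_1(E_2)^2=2xy,\qquad c_1(E_\varphi)^2=2(1-x)(n-y)$$
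are non-positive, and their sum is at most $-2(|y|-r)$. From $k(E_2)\ge0$ we get $\ch_2(E_\varphi)\ge-1-c_1(E_2)^2/2s$. Therefore
$$d(E_\varphi)\le\frac{c_1(E_\varphi)^2+c_1(E_2)^2}{r}+2r<-2(2r-1)+2r<0 .\qedhere$$
\end{proof}

Fix such a $\delta$.

\begin{Prop}\label{compact}
For generic $v$ there are no solutions on $E^\ell$ with $\ell>0$, and none of type $1<a<r$. The space of solutions on $E$, modulo $\cG$, is compact.
\end{Prop}

\begin{proof}
Suppose $t>0$ and $a\ge2$. At every point the $s_j$ span $E_\varphi$, so the commutators $C$ span $\mathfrak{sl}(E_\varphi)$. The variations of $v$ therefore have dense image in
$$L^6\big(\Lambda^+\otimes\mathfrak{su}(E_\varphi)\big)\oplus L^6(S^-\otimes E_\varphi).$$

In type $r$ this is the whole target, and $\cG$ acts freely. By Sard--Smale the solutions are regular for generic $v$. Their index is
$$2d(E^\ell)-1=2\big(2k+m-(2r-1)\ell\big)-1,$$
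which is negative if $\ell>0$.

For $1<a<r$ we may assume $b_+=1$. Restrict (\ref{eqs}) to $E_\varphi$. This gives a closed system for $t>0$, an arbitrary unitary connection on a bundle of rank $a$, and a unit spinor generating that bundle. The full unitary gauge group acts freely, and the index is $2d(E_\varphi)$ because $1-b_1+b_+=0$. Discard the one harmonic component of the trace of the curvature equation, which raises the index by one.

Adding a scalar one-form to the connection leaves $P$, $\Pi$ and $\xi$ unchanged, and changes the trace of the equation by $a$ times $d^+$ of that form. These variations and those of $v$ make the universal linearisation onto. By (\ref{middle}) the index is $2d(E_\varphi)+1<0$, so for generic $v$ there are no such solutions.

Only countably many bundles are involved, so one $v$ serves for all. Together with (\ref{typeone}) this excludes $\ell>0$, and compactness follows from (\ref{limits}).
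\end{proof}

\section{Computing the invariant}

We now prove (\ref{recursion}). A solution of type $r$ has trivial stabiliser in $\cG$. A solution of type one splits as $L\oplus E'$, with $L=E_\varphi$ and $E'$ irreducible. Its stabiliser is the circle of scalars on $E'$, which acts on the line $\lambda$ with weight $c_1(E')\cdot f=1$.

Add to the triple $(A,\varphi,t)$ a unit vector in $\lambda$. Near the solutions $\cG$ now acts freely, and the quotient $\cB$ is a Banach manifold with boundary $\{t=0\}$. Rotating the unit vector gives a circle action on $\cB$. Its fixed points are the triples of type one, and it is free elsewhere.

The bundle $E$ descends to an equivariant bundle $\widehat\EE$ on $\cB\times X$. The class $u=c_1(\lambda)$ is the generator of the equivariant cohomology of a point. Let $\Theta$ be the degree two part of $\ch(\widehat\EE)/[X]$, and consider
$$z=u^i\Theta^j,\qquad i+j=2k+m-1 .$$

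By (\ref{compact}) the solutions in $\cB$ form a compact set, so they have an equivariant thickening. Apply the localisation formula for a circle action on a manifold with boundary \cite{Ka} to the product of $z$ and the Thom class. It gives
\begin{equation}\label{loc}
\int_{\{t=0\}/S^1}z\ =\ \pm\,\mathop{\mathrm{Res}}_{u=0}\ \int_{\mathrm{Fix}}\frac{z}{\mathrm{Euler}(\mathcal N)} .
\end{equation}
Here the sign is universal. The fixed solutions carry the virtual class of the invariant part of the equations, and $\mathcal N$ is the index of the moving part.

\medskip
\noindent\emph{The boundary.} Let $\cI$ be the Dirac index bundle over $M(r,k)$, of rank $m$, as in (\ref{chind}). At $t=0$ the Dirac equation is linear. Represent it by a map of vector bundles $\cI_0\to\cI_1$. The solutions then form the zero set of a section of the obstruction bundle $\cI_1\otimes\mathcal O(1)$ over $\mathbb P(\cI_0)$. There $\lambda=\mathcal O(1)$ and $\Theta=I_1(1)$. Integrating the Euler class over the fibres, the left side of (\ref{loc}) is
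$$\int_{M(r,k)}I_1(1)^j\,c_{i-m+1}(-\cI).$$

\medskip
\noindent\emph{The fixed set.} On split triples the equations decouple into (\ref{SW}) and the instanton equation on $E'$. The complex orientation is the product of the complex orientations of these two problems. So each copy of a moduli space in (\ref{typeone}) carries its own virtual class, multiplied by the sign of the corresponding solution of (\ref{SW}). On such a copy $\widehat\EE=L\oplus(\EE'\otimes\lambda)$, where $\EE'$ is the universal bundle for $E'$.

For $c=f$ the integrand depends only on the line bundle $L$, and not on the solution it carries. These contributions cancel, by (\ref{abelian})(b).

For $c=0$ the line $L$ is trivial, $\Theta=I_1(1)$, and the sign of Taubes' solution does not depend on $r$, $k$ or $m$. Let $\cI'$ be the Dirac index of $\EE'$. It has rank $m$ and is given by (\ref{chind}), since $E'=E_{r-1,k+m}\otimes L_f^m$.

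The spinors in $E'$ contribute $\cI'\otimes\lambda$ to $\mathcal N$. The off-diagonal part of the connection contributes minus the Dirac indices of $\EE'\otimes\lambda$ and of its dual. As the Todd class is rationally trivial, the index of the dual is rationally the dual of the index. So $\mathcal N=-(\cI'\otimes\lambda)^*$ rationally, and
$$\mathrm{Euler}(\mathcal N)^{-1}=(-1)^m\sum_l c_l(\cI')\,u^{m-l}.$$

\medskip
It follows that, for a sign $\epsilon$ independent of $r,k,m,i,j$,
$$\int_{M(r,k)}I_1(1)^jc_{i-m+1}(-\cI)=\epsilon\,(-1)^{m+1}\int_{M(r-1,k+m)}I_1(1)^jc_{i+m+1}(\cI').$$
Reorienting as in (\ref{recursion}) removes $\epsilon$. Now use (\ref{chind}) and $c_2=\frac12\ch_1^2-\ch_2$.
\begin{itemize}
\item For $(k,m)=(1,-1)$ we get $\alpha_r+\beta_r-\gamma_r=D_{r-1}$.
\item For $(k,m)=(0,1)$ we get $D_r=\alpha_{r-1}-\beta_{r-1}-\gamma_{r-1}$.
\item For $(k,m)=(1,0)$, the class $z=\Theta$ gives $\alpha_r=\alpha_{r-1}$, and $z=u$ gives $\alpha_r+\beta_r=-(\alpha_{r-1}-\beta_{r-1})$.
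\end{itemize}
This proves (\ref{recursion}).

\section{Twisting by flat line bundles}

Let $p$ be a prime, and let $G=H^1(X;\F_p)$ have order $p^b$. Regard its elements as flat line bundles of order dividing $p$. Tensoring with one of them preserves the topological type of a bundle of rank $p$, and its determinant connection. So $G$ acts on $\cB^*$, preserving the instanton equation and the complex orientation. For $p=2$ this action was used on homology tori by Ruberman and Saveliev \cite{RS}.

Each element of the stabiliser of a connection gives a parallel line subbundle of $\End E$, and distinct elements give orthogonal subbundles. So stabilisers have order at most $p^2$.

\begin{Lem}\label{divisible}
If $X$ is $p$-prepared and $b\ge2$, then the numbers $D_p$, $72p^6\alpha_p$, $72p^6\beta_p$ and $72p^6\gamma_p$ are integers divisible by $p^{b-2}$.
\end{Lem}

\begin{proof}
We use a theorem of Browder \cite{Br}; see also \cite{Ad}. Suppose an elementary abelian $p$-group $G$ acts smoothly on a closed oriented manifold, preserving orientation. Then the integral of a top-degree class which comes from integral Borel cohomology is divisible by the size of the smallest orbit.

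Apply this to the double of a compact invariant neighbourhood of $M(p,k)$ in a $G$-equivariant thickening, extending the Thom class by zero. We find that virtual integrals of classes from $H^*_G(\cB^*;\Z)$ are divisible by $p^{b-2}$. This deals with $D_p$.

The projective universal bundle is $G$-equivariant. Let $x_i$ be its Chern roots, with $\sum x_i=0$. The classes $\sum_i(px_i)^j$ are integral characteristic classes of $PU(p)$, since they are the Newton classes of the virtual representation $\psi^p(\mathbb C^p)\otimes\det^{-1}$. Define $\tilde I_j$ as we defined $I_j$, but with $\sum_i\exp(x_i+\mu(E_{p,1}))$ in place of $\ch(\EE)$. Then
$$(j+2)!\,p^{j+2}\tilde I_j(1)\qquad\text{and}\qquad(j+1)!\,p^{j+1}\tilde I_j(f)$$
come from $H^*_G(\cB^*;\Z)$. The two Chern characters differ by the factor $\exp(-\tilde I_1(f))$, so
$$I_1(1)=\tilde I_1(1),\quad I_2(1)=\tilde I_2(1)-\tilde I_1(1)\tilde I_1(f),\quad I_2(f)=\tilde I_2(f)-\tfrac12\tilde I_1(f)^2 .$$
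The factor $72p^6$ clears all the denominators.
\end{proof}

\begin{Prop}\label{bound}
Every symplectic Calabi--Yau four-manifold with $b_1>0$ has $\dim H^1(X;\F_p)\le11$ for every prime $p$.
\end{Prop}

\begin{proof}
A cover of degree prime to $p$ does not decrease $b$. So by (\ref{prepare}) we may assume that $X$ is $p$-prepared. Suppose $b\ge12$. The $p$-adic valuation of $72p^6$ is at most $9$, so $D_p$, $\alpha_p$, $\beta_p$ and $\gamma_p$ all have positive valuation.

If $p=2$ this contradicts $\alpha_2+\beta_2-\gamma_2=D_1=1$. If $p$ is odd, then $\beta_r=\beta_p+2(p-r)\alpha_p$ has positive valuation for $2\le r\le p$. So (\ref{poly}) gives $D_p\equiv D_{p-2}\equiv\dots\equiv D_1=1$ modulo $p$, again a contradiction.
\end{proof}

\section{Constructing the torus bundle}

For a finite cover $Y$ of $X$, let $\widehat Y$ be the $\Z^2$-cover induced by the map to the torus. Put $\Delta_Y=\pi_1\widehat Y$ and $U_Y=H_1(\widehat Y;\Z)$. The latter is a finitely generated $\Z[\Z^2]$-module. Let $\widehat\Phi\in H_2(\widehat Y;\Z)$ be the class of a regular fibre of $\widehat Y\to\R^2$.

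We use two results of Hall \cite{Ha}. A finitely generated $\Z[\Z^2]$-module is residually finite. It also becomes a free $\Z[1/d]$-module after inverting a suitable integer $d$.

\begin{Lem}\label{surface}
The group $U_Y$ is torsion-free. For each prime $p$, the space $\widehat Y$ has the mod $p$ cohomology ring of a closed oriented surface of genus $g_p(Y)\le1$, with fundamental class $\widehat\Phi$.
\end{Lem}

\begin{proof}
Let $Y_n$ be the cover of $Y$ defined by $n\Z^2$. The five-term exact sequence gives
\begin{equation}\label{five}
\dim\,(U_Y/p)_{n\Z^2}+1\ \le\ \dim H_1(Y_n;\F_p).
\end{equation}
Every finite quotient module of $U_Y/p$ is a quotient of one of these groups of coinvariants. So (\ref{bound}) and residual finiteness give $\dim U_Y/p\le10$.

Let $\Lambda=\F_p[\Z^2]$ and $H_i=H_i(\widehat Y;\F_p)$. For a finite module, $\Ext^j(\,\cdot\,,\Lambda)$ vanishes unless $j=2$. Poincar\'e duality and the universal coefficient spectral sequence then give $H_3=H_4=0$. Since $\chi(Y)=0$, the module $H_2$ has rank zero. So
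$$H_2\cong H^2(Y;\Lambda)=\Ext^2(H_0,\Lambda)=\F_p .$$
The generator is pulled back from the torus, so it is $\widehat\Phi$. It is an integral class, so $U_Y$ has no $p$-torsion.

When a $\Z^2$-cover of a closed oriented four-manifold has finite-dimensional homology over a field, it satisfies Poincar\'e duality in dimension two. This is Barge's extension \cite{Bar} of Milnor's duality theorem. So the cup product on $H^1(\widehat Y;\F_p)$ is non-degenerate. It is alternating also for $p=2$, because $U_Y$ is torsion-free and so the Bockstein vanishes. This defines $g_p(Y)\le5$.

Let $\Delta'$ be the kernel of $\Delta_Y\to U_Y/p$. The group $\pi_1Y/\Delta'$ is finite-by-$\Z^2$, so it has a torsion-free subgroup of finite index. Hence $\Delta'=\Delta_{Y'}$ for a finite cover $Y'$. By Smith theory, the mod $p$ Euler characteristic is multiplicative in regular covers of $p$-power degree. So
$$1-g_p(Y')=p^{2g_p(Y)}\big(1-g_p(Y)\big).$$
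If $g_p(Y)\ge2$, iteration contradicts the bound on the genus.
\end{proof}

So far we have used the recursion to show that $\pi_1X$ has few finite quotients. We next use it to show that it has enough.

\begin{Lem}\label{genusone}
For each prime $p$ there is a finite cover $Y$ with $g_p(Y)=1$.
\end{Lem}

\begin{proof}
Suppose not, and let $Y$ be any prepared finite cover. In a finite quotient $Q$ of $\pi_1Y$, the image $\bar\Delta$ of $\Delta_Y$ has order prime to $p$. Otherwise the preimage of a subgroup of $\bar\Delta$ of order $p$ would define a cover with $g_p>0$. So $H^2(Q;\F_p)=H^2(Q/\bar\Delta;\F_p)$. Since $Q/\bar\Delta$ is a quotient of $\Z^2$, every class in $H^2(Y;\F_p)$ pulled back from $Q$ is a multiple of $\Phi$.

A point of $M(r,0)$ gives a representation $\pi_1Y\to PU(r)$, and the obstruction to lifting it to $SU(r)$ is $\pm e$ modulo $r$. The preimage in $SU(r)$ of its image is finitely generated and linear, hence residually finite. So it has a finite quotient into which the centre of $SU(r)$ injects. The obstruction is therefore pulled back from a finite quotient of $\pi_1Y$. If $p$ divides $r$, this makes $e$ a multiple of $\Phi$ modulo $p$. But $e\cdot f=1$ and $\Phi\cdot f=0$. Thus $D_r=0$ whenever $p$ divides $r$.

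If $p$ is odd, take $Y$ to be $5p$-prepared. The polynomial in (\ref{poly}) vanishes at $p$, $3p$ and $5p$, which contradicts $D_1=1$.

If $p=2$, start from a cover with $g_3=1$. By (\ref{five}) and (\ref{prepare}) it has a $6$-prepared cover $Y$ with $\dim H^1(Y;\F_3)\ge3$. Then $3$ divides $D_3$, by (\ref{divisible}). On the other hand $D_2=D_4=D_6=0$, so $\beta_3=\beta_5=0$. By (\ref{poly}) we get $\beta_2=0$ and $D_3=D_1=1$, a contradiction.
\end{proof}

\begin{Lem}\label{residual}
There is a finite cover $Y$ with $U_Y\cong\Z^2$ such that $R=[\Delta_Y,\Delta_Y]$ lies in every subgroup of finite index in $\pi_1Y$.
\end{Lem}

\begin{proof}
By Hall's second result, $U_Y$ has rank $2g_p(Y)\le2$ for almost all $p$. If $g_p(Y)=1$, lifts of a basis of $U_Y/p$ span a free pure submodule of $U_Y\otimes\Z_{(p)}$ of full rank. So $U_Y\otimes\Z_{(p)}$ is free of rank two. For a further finite cover $Y'$, the map $U_{Y'}\to U_Y$ has finite cokernel. It is injective, since $U_{Y'}$ is torsion-free of rank at most two. So $g_p(Y')=1$ as well.

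A cover with $g_3=1$ has $g_p=1$ for almost all $p$. Applying (\ref{genusone}) to the remaining primes and taking a common cover, we get $Y$ with $g_p(Y)=1$ for all $p$. Then $U_Y$ is free of rank two after inverting some $d$, and after localising at each prime dividing $d$. So $U_Y\cong\Z^2$.

By (\ref{surface}), the cup product of a basis of $H^1(\widehat Y;\Z)$ takes the value $\pm1$ on $\widehat\Phi$. The same holds for any finite cover $Y'$ of $Y$. Pull the basis back to $\widehat Y'$, and evaluate its product on $\widehat\Phi'$. Computing in $\widehat Y'$ gives $\pm[U_Y:U_{Y'}]$. Pushing forward to $\widehat Y$ gives $\pm[\Delta_Y:\Delta_{Y'}]$. Since $[U_Y:U_{Y'}]=[\Delta_Y:\Delta_{Y'}R]$, we conclude that $R\subset\Delta_{Y'}$.
\end{proof}

\begin{proof}[Proof of (\ref{main})]
Take $Y$ and $R$ as in (\ref{residual}). The group $\Gamma'=\pi_1Y/R$ is an extension of $\Z^2$ by $\Z^2$, so it is residually finite. Hence $R$ is the intersection of the subgroups of finite index in $\pi_1Y$, and so also in $\pi_1X$.

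A finitely generated abelian-by-polycyclic group is residually finite, by the theorem of Jategaonkar and Roseblade \cite{Ja,Ro}. Applied to $\pi_1Y/[R,R]$, this shows that $R$ is perfect. So the cover $\widetilde X$ with group $R$ has $H_1(\widetilde X)=0$.

The next step is a standard argument, as in \cite{Hi}. The ring $\Lambda=\Z\Gamma'$ is a Noetherian domain, and $H^j(\Gamma';\Lambda)=0$ for $j\le3$. By duality $H_4(\widetilde X)=0$ and
$$H_3(\widetilde X)\cong H^1(Y;\Lambda)=H^1(\Gamma';\Lambda)=0 .$$
Tensoring with the skew field of fractions of $\Lambda$ and using $\chi(Y)=0$, we see that $H_2(\widetilde X)$ is a torsion module. But $H_2(\widetilde X)\cong H^2(Y;\Lambda)$ embeds in $\Hom_\Lambda(H_2(\widetilde X),\Lambda)=0$. So $\widetilde X$ is acyclic.

The group $\Gamma=\pi_1X/R$ acts freely on the acyclic manifold $\widetilde X$, so it is torsion-free. The kernel of $\Gamma\to\Z^2$ is virtually $\Z^2$, hence the group of a torus or a Klein bottle. Such an extension is the fundamental group of a bundle $Z$ over $T^2$ with that fibre \cite[Chapter 5]{Hi}. As $Z$ is aspherical and $\widetilde X$ is acyclic, the classifying map $X\to Z$ is a homology isomorphism. So $Z$ is orientable and the fibre is a torus.
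\end{proof}

\begin{proof}[Proof of (\ref{homeo})]
If $b_1>0$ then $R$ is trivial, so $X\to Z$ is a homotopy equivalence. Homotopy equivalent closed aspherical four-manifolds with polycyclic fundamental group are homeomorphic \cite[\S11.5]{FQ}.

If $b_1=0$, then (\ref{BL}) shows that finite covers have degree at most two. So $\pi_1X$ has order at most two. If it is trivial, $X$ is spin, so it has the form of the K3 surface by Rokhlin's theorem and (\ref{BL}). Freedman's theorem then applies \cite{FQ}. Otherwise $X$ has an even form of rank $10$ and signature $-8$, is not spin, and has spin universal cover. For a smooth manifold with group $\Z/2$ these data determine the homeomorphism type \cite{HK}, which is that of the Enriques surface.
\end{proof}

\section{Appendix}

We prove (\ref{limits}). The arguments are the usual ones, arranged so that no derivatives of the non-local terms are needed. Constants depend only on the fixed data and on $\|\eta(t,\xi)\|_{L^\infty}$.

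\subsection{A priori bounds}

At a point write $\varphi=e_1\otimes u_1+e_2\otimes u_2$, with $e_1,e_2$ orthonormal and $u_1\perp u_2$. Then
$$\langle q(\varphi)\varphi,\varphi\rangle=|\varphi|^4-\tfrac12(|u_1|^4+|u_2|^4)\ge\tfrac12|\varphi|^4,$$
while $\tr_Eq(\varphi)$ has operator norm at most $\frac12|\varphi|^2$. Since $0\le\Pi\le\frac12$, a solution of (\ref{eqs}) satisfies
$$\langle F_A^+\varphi,\varphi\rangle\ge\tfrac t4|\varphi|^4-C|\varphi|^2,\qquad |D_A\varphi|\le C .$$
The integrated Weitzenb\"ock formula gives $\int|\nabla_A\varphi|^2+\frac t4\int|\varphi|^4\le C$. As $\|\varphi\|_{L^2}=1$, this bounds $t$. Pairing the weak form of the same formula with $|\varphi|^{2j}\varphi$, and using Kato's inequality, gives
$$\int\big|d|\varphi|^{j+1}\big|^2\le C(j+1)^2\int\big(1+|\varphi|^{2j+2}\big).$$
Moser iteration now bounds $\|\varphi\|_{L^\infty}$, and the equation bounds $\|F_A^+\|_{L^\infty}$. The Chern--Weil formula then bounds both $\ell$ and $\|F_A\|_{L^2}$.

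\subsection{Limits}

Consider connections on $E^\ell$, with fixed determinant, whose self-dual curvature is uniformly bounded. We use Uhlenbeck's theorems on Coulomb gauges and removable singularities \cite{U1,U2} in the following form; compare \cite[\S4.4]{DK} and \cite[\S3]{Kr}. After passing to a subsequence, the curvature concentrates at a finite set $T$. Off $T$ the connections converge up to gauge, weakly in $L^6_1$ on compact sets. The limit extends as an $L^6_1$ connection on a bundle over $X$ with the same determinant.

The Chern--Weil forms converge as distributions off $T$. At $T$ only the anti-self-dual curvature can concentrate. So the new bundle is $E^{\ell'}$ with $\ell'\ge\ell$, and equality holds exactly when $T$ is empty.

By the elliptic estimate, a subsequence of the spinors converges in the same sense. The limit is bounded and has norm one. Off $T$ it satisfies a Dirac equation with bounded right-hand side, so it extends over $X$ in $L^6_1$.

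Both connections and spinors converge uniformly on compact subsets of $X\setminus T$. For each of our isotopies, the points whose tracks meet $T$ lie on finitely many curves. So the $s_j'$ converge boundedly almost everywhere, and hence so do the $s_j$, $P$ and $h$. The curvatures are bounded in $L^2$ and converge weakly, so $\xi$ converges.

If $\delta$ and $v$ are fixed, then $\rho$, $\Pi$, $V_0$ and $V_1$ also converge. So the right-hand sides of (\ref{eqs}) converge in $L^6$, and the limit is a solution. If $T$ is empty, the elliptic estimate in Coulomb gauge relative to the limit gives strong convergence in $L^6_1$.

\end{document}
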